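\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\ZZ{{\mathbb Z}}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Singular integrals of systems of forms and rational singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the singular integral of a system of complex forms of equal degree converges absolutely if and only if the forms define a complete intersection with rational singularities. For real forms, the same condition is sufficient.
\end{abstract}

\maketitle

\section{Introduction}

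The aim of this paper is to determine when the singular integral of a system of complex forms of equal degree converges absolutely. For one form, Igusa answered this by resolution of singularities. For several forms, a resolution measures tubes around the zero set, but does not directly control the absolute value of an oscillatory integral. We get around this by showing that, for a suitable weight, the oscillatory integral is positive.

Here is the setting. Let $K$ be $\RR$ or $\CC$, and put $\psi(w)=e^{i\re w}$. For a polynomial $f$ and a Schwartz function $\varphi$ on $K^n$, let
$$I_\varphi(f)=\int_{K^n}\varphi(x)\psi(f(x))\,dx.$$
Given $F=(F_1,\ldots,F_r)$ and $\theta\in K^r$, we write $f_\theta=\sum_i\theta_iF_i$. The singular integral of $F$ with weight $\varphi$ is $\int_{K^r}I_\varphi(f_\theta)\,d\theta$. Following Weil \cite{We}, we say that $F$ satisfies \emph{condition} (A) over $K$ if this integral converges absolutely for all $\varphi$, uniformly on compact subsets of the Schwartz space. Our main theorem identifies this condition geometrically.

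\begin{theorem}\label{main}
Let $F_1,\ldots,F_r\in\CC[x_1,\ldots,x_n]$ be forms of the same degree $d\geq2$, and let $X\subset\CC^n$ be the scheme they define. The following are equivalent:
\begin{enumerate}
\item[(i)] $X$ has codimension $r$ and rational singularities.
\item[(ii)] $F$ satisfies condition {\rm (A)} over $\CC$.
\end{enumerate}
If these hold and the $F_i$ have real coefficients, then $F$ also satisfies condition {\rm (A)} over $\RR$.
\end{theorem}

Condition (A) is the local hypothesis in Weil's Poisson formula for a polynomial map. The case $r=1$ goes back to Igusa \cite{Ig}, who raised the problem of extending his theory to several polynomials; see Lichtin \cite{Li} for work on this question. The closest general results concern a weaker property than (A). A flat map whose fibers have rational singularities pushes smooth, compactly supported measures to measures with continuous density. This is due to Aizenbud and Avni \cite{AA} over non-archimedean fields and to Reiser \cite{Re} in the archimedean case; see also \cite{GHS}. Such a density need not have an integrable Fourier transform, and Theorem~\ref{main} is in fact false for forms of different degrees (Remark~\ref{example}). We do not treat non-archimedean fields, and we claim no converse over $\RR$.

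For nonsingular systems, the methods based on Weyl differencing \cite{Bi}, \cite{RM} give absolute convergence only when $n$ is exponentially large in $d$. With smooth weights, we obtain it in the whole Fano range.

\begin{corollary}\label{fano}
Suppose that the Jacobian matrix of $F$ has rank $r$ at every point of $X\setminus\{0\}$. Then {\rm (A)} holds over $\CC$ if and only if $n>dr$. For real forms, $n>dr$ implies {\rm (A)} over $\RR$.
\end{corollary}

Our method also gives pointwise estimates, which hold for all forms, however degenerate. Let $S$ be the space of complex forms of degree $d\geq 2$ in $n$ variables.

\begin{theorem}\label{pointwise}
The function
$$J(f)=\int_{\CC^n}e^{-|x|^{2d}}\psi(f(x))\,dx$$
is positive on $S$, and $-\log J$ differs from a plurisubharmonic function by a bounded function. Moreover, for every $\epsilon>0$ there are continuous seminorms $N$ and $N_\epsilon$ on the Schwartz spaces of $\CC^n$ and $\RR^n$ such that
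$$|I_\varphi(f)|\leq N(\varphi)\,J(f)\quad(K=\CC),$$
$$|I_\varphi(f)|\leq N_\epsilon(\varphi)\,(1+|f|)^{\epsilon}J(f)^{1/2}\quad(K=\RR)$$
for all $f\in S$ with coefficients in $K$.
\end{theorem}

There is also a purely algebraic consequence: rational singularities limit the number of degenerate members of the linear system.

\begin{corollary}\label{degenerate}
Assume {\rm (i)}, and let $q,s\geq1$. Let $Z\subset\CC^r$ be a closed algebraic cone such that for each $\theta\in Z$, the form $f_\theta$ vanishes to order at least $q$ along some linear subspace of codimension $s$, which may depend on $\theta$. Then $\dim Z<s/q$.
\end{corollary}

Two ingredients enter the proof of Theorem~\ref{main}. Inversion of Adjunction for local complete intersections \cite{EM} turns (i) into a volume estimate, which bounds the regularized singular integral. To insert absolute values, we show that the Fourier transform of the invariant measure on the complex Veronese cone is a positive function, given by a Hodge norm. This is done in Section 2, and the statements above are deduced in Section 3.

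The link between Hodge theory and the asymptotics of integrals attached to one isolated singularity is classical (see Loeser \cite{Lo}). What we need is an identity of distributions on all of $S$, across the discriminant. The differential equations used to prove it form the tautological system of Lian, Song and Yau \cite{LSY}. For a different approach to uniform bounds for complex oscillatory integrals, see Wright \cite{Wr}.

\section{The Fourier transform of the Veronese cone}

Let $\kappa=[K:\RR]$, let $M=\dim S$, and let $S_K\subseteq S$ consist of the forms with coefficients in $K$. We choose real linear forms $\ell_1,\ldots,\ell_M$ whose $d$th powers are a basis of $S$, and we use the norm $|\sum_j\tau_j\ell_j^d|=\max_j|\tau_j|$. The closed unit ball of $S_K$ is denoted by $B_K$. We write $\Delta$ both for the discriminant and for its zero set, and $D$ for its degree.

Let $v:K^n\to S_K^\vee$ be the Veronese map, $v(x)(f)=f(x)$. For a Schwartz function $\gamma$ on $S_K$, put $\widehat\gamma(\xi)=\int\gamma(\eta)\psi(\xi(\eta))\,d\eta$. The Fourier transform of the measure $v_*(dx)$ is the tempered distribution $h_K$ on $S_K$ given by
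$$\langle h_K,\gamma\rangle=\int_{K^n}\widehat\gamma(v(x))\,dx.$$
It is homogeneous of degree $-\kappa n/d$ under positive dilations. It controls oscillatory integrals, because
\begin{equation}\label{conv}
I_\varphi(f)=\langle h_K,\gamma(\,\cdot-f)\rangle\qquad\text{when }\varphi=\widehat\gamma\circ v.
\end{equation}

Since in the applications we may add variables, we assume in this section that $n=dm$ with $m$ even. We also assume $d\geq3$; the case $d=2$ is covered by Remark~\ref{quadrics}.

For $f\notin\Delta$, let $V_f\subset\PP^{n-1}$ be the corresponding hypersurface. The groups
$$H^{n-1}(\PP^{n-1}\setminus V_f)\simeq H^{n-2}_{\rm prim}(V_f)(-1)$$
form a polarized variation of Hodge structure. Let $\Omega$ be the contraction of $dx_1\wedge\cdots\wedge dx_n$ with the Euler field, and let $\omega_f$ be the class of $\Omega/f^m$. By \cite{Gr1}, this class is nonzero and spans the last nonzero step of the Hodge filtration. The curvature formula of \cite{Gr2} shows that
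$$u(f)=-\log\|\omega_f\|^2$$
is plurisubharmonic on $S\setminus\Delta$, where $\|\cdot\|$ is the Hodge norm. For $g\in GL_n(\CC)$ we have
\begin{equation}\label{equiv}
u(f\circ g)=u(f)+2\log|\det g|.
\end{equation}
In particular, $u(\lambda f)=u(f)+2m\log|\lambda|$.

Let $\Delta^\circ$ be the set of forms whose hypersurface has exactly one singular point, an ordinary double point. It is smooth, connected, and Zariski open in $\Delta$. The set $\Sigma=\Delta\setminus\Delta^\circ$ has codimension at least two in $S$.

\begin{lemma}\label{extension}
The function $u$ extends to a plurisubharmonic function on $S$ satisfying {\rm (\ref{equiv})}. There is an integer $a\leq0$ such that near each point of $\Delta^\circ$, the function $e^{-u}/|\Delta|^{a}$ extends to a positive continuous function.
\end{lemma}

\begin{proof}
As $\dim V_f$ is even, the local monodromy at a point of $\Delta^\circ$ is a reflection. On the local double cover $w^2=\Delta$ the period map therefore extends holomorphically \cite{Gr2}, and the line bundle spanned by $\omega$ extends with a smooth metric. By regularity of the Gauss--Manin connection, $\omega$ is a meromorphic section of this bundle. It has no zeros or poles off $w=0$, so it is $w^a$ times a generator. The integer $a$ is constant along $\Delta^\circ$.

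To prove $a\leq0$, we exhibit a nonzero period of a singular form. Write the variables as $x_{jk}$, with $j\leq m$ and $k\leq d$, and let $f_0=\sum_jx_{j1}\cdots x_{jd}\in\Delta$. Let $\Gamma\subset\{f_0=1\}$ consist of the points
$$x_{jk}=s_j^{1/d}t_{jk},\qquad s_j\geq0,\quad\sum_js_j=1,\quad|t_{jk}|=1,\quad\prod_kt_{jk}=1.$$
The locus where some $s_j$ vanishes has codimension $d$ in $\Gamma$. Hence $\Gamma$ is a compact semialgebraic cycle of dimension $n-1$. On $\{f_0=1\}$ the form $\Omega/f_0^m$ is $d$ times the Gelfand--Leray form. On $\Gamma$ it is thus a nonzero multiple of
$$ds_1\wedge\cdots\wedge ds_{m-1}\wedge\bigwedge_{j\leq m,\ k<d}\frac{dt_{jk}}{t_{jk}},$$
whose integral is nonzero.

For $f$ near $f_0$, the image of $\Gamma$ in $\PP^{n-1}$ misses $V_f$, and $\int_\Gamma\Omega/f^m$ stays away from zero. Choose a point of $\Delta^\circ$ close to $f_0$. Near this point flat sections have bounded Hodge norm, so $\|\omega_f\|$ is bounded below. This gives $a\leq0$.

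It follows that $u$ is locally bounded above along $\Delta^\circ$, and extends plurisubharmonically to $S\setminus\Sigma$. It then extends across $\Sigma$, which has codimension at least two. Finally, (\ref{equiv}) persists, because plurisubharmonic functions that agree almost everywhere are equal.
\end{proof}

We put
$$U(f)=\max_{\eta\in B_\CC}u(f+\eta).$$
This is a finite plurisubharmonic function on $S$. To compare it with averages of $e^{-u}$ we use a standard estimate in one variable, whose proof is postponed to the end of the section.

\begin{lemma}\label{onevar}
Let $0<b<\kappa$, and let $w$ be subharmonic on $\CC$, with $w(\tau)\leq b\log^+|\tau|+O(1)$. There is a constant $C$, depending only on $b$ and $K$, such that
$$\int_{\tau\in K,\ |\tau|\leq1}e^{-w(\tau)}\,d\tau\leq C\exp\Bigl(-\max_{\tau\in\CC,\ |\tau|\leq1}w(\tau)\Bigr).$$
\end{lemma}

\begin{lemma}\label{average}
For $0<p<d$ there is a constant $C$ such that for all $f\in S$ and $\rho\geq1$,
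$$\int_{B_K}e^{-p\kappa u(f+\rho\eta)/2}\,d\eta\leq Ce^{-p\kappa U(f)/2}.$$
\end{lemma}

\begin{proof}
Let $\ell$ be one of the $\ell_j$, and complete it to a system of coordinates. For $|\tau|\geq1$, let $g_\tau$ multiply $\ell$ by $\tau^{-1/d}$ and fix the other coordinates. By (\ref{equiv}),
$$u(f+\tau\ell^d)=\tfrac2d\log|\tau|+u(f\circ g_\tau+\ell^d).$$
Since $u$ is bounded above on bounded sets, we get
$$u(f+\tau\ell^d)\leq\tfrac2d\log^+|\tau|+O(1),$$
locally uniformly in $f$. The same bound then holds for the plurisubharmonic functions
$$u_j(f)=\max_{|\tau_1|,\ldots,|\tau_j|\leq1}u(f+\tau_1\ell_1^d+\cdots+\tau_j\ell_j^d).$$
Note that $u_0=u$ and $u_M=U$. We integrate over $\tau_1,\ldots,\tau_M$ in turn, applying Lemma~\ref{onevar} to $p\kappa u_{j-1}/2$ at step $j$, with $b=p\kappa/d$. This proves the case $\rho=1$. By homogeneity, the same inequality holds for any $\rho$, with $U(f)$ replaced by the maximum of $u$ on $f+\rho B_\CC$. For $\rho\geq1$, this maximum is at least $U(f)$.
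\end{proof}

We can now prove the positivity statement.

\begin{theorem}\label{positivity}
The function $e^{-u}$ is locally integrable on $S$, and $h_\CC=c\,e^{-u}$ as distributions, for a constant $c>0$.
\end{theorem}

\begin{proof}
Put $h=e^{-u}$. Lemma~\ref{average} with $K=\CC$ and $p=2$ gives $h\in L^2_{\rm loc}(S)$. This forces $a=0$ in Lemma~\ref{extension}, so $h$ is continuous on $S\setminus\Sigma$. Being homogeneous, $h$ is tempered.

Let $\partial_\alpha$ be the holomorphic derivative with respect to the coefficient of $x^\alpha$, and consider the operators
$$P=\partial_\alpha\partial_\beta-\partial_{\alpha'}\partial_{\beta'},\qquad\alpha+\beta=\alpha'+\beta'.$$
They annihilate $f(x)^{-m}$ for every $x$, hence all periods of $\omega_f$. Since $\omega_f$ has pure Hodge type, $h$ is locally a Hermitian form with constant coefficients in these periods. Therefore $Ph=0$ on $S\setminus\Delta$.

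We show that $Ph=0$ on $S$ by a cut-off argument, as in \cite{HP}. Let $\phi$ be a test function supported in a small neighborhood of a point of $\Delta^\circ$. Let $\chi_\epsilon$ be equal to one near $\Delta$ and supported within distance $\epsilon$ of it, with derivatives of order $k$ of size $O(\epsilon^{-k})$. Then
$$\langle Ph,\phi\rangle=\int h\,P(\chi_\epsilon\phi).$$
The function $P(\chi_\epsilon\phi)$ has size $O(\epsilon^{-2})$ and support of volume $O(\epsilon^2)$, so it is bounded in $L^1$. If $h'$ is smooth, then $\int h'P(\chi_\epsilon\phi)=\int\chi_\epsilon\phi\,Ph'$ tends to zero. Approximating $h$ uniformly by such $h'$ gives $\langle Ph,\phi\rangle=0$.

Thus $Ph$ is supported on $\Sigma$. We repeat the construction with an arbitrary test function and cut-offs around $\Sigma$. The support of $P(\chi_\epsilon\phi)$ now has volume $O(\epsilon^4)$, so this function is bounded in $L^2$. The $L^2$ norm of $h$ on that support tends to zero, and again $\langle Ph,\phi\rangle=0$. As $h$ is real, we also have $\overline Ph=0$.

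Let $T$ be the inverse Fourier transform of $h$. The symbols of the operators $P$ generate the ideal of the Veronese cone $\mathcal C=v(\CC^n)$. These symbols and their conjugates annihilate $T$. Since $\mathcal C\setminus\{0\}$ is smooth, away from the origin $T$ is the direct image of a distribution on $\mathcal C\setminus\{0\}$. By (\ref{equiv}), that distribution is invariant under $SL_n(\CC)$, which acts transitively. It is therefore a multiple $c'v_*(dx)$ of the invariant measure.

Consequently $T-c'v_*(dx)$ is supported at the origin, and $h-c'h_\CC$ is a polynomial in the real coordinates of $S$. This polynomial is homogeneous of degree $-2m$, so it is zero. Testing against a Gaussian gives $c'>0$.
\end{proof}

For the real case we need two consequences of the nilpotent orbit theorem and the norm estimates of \cite{Sch} and \cite{CKS}. Consider a polarized integral variation of Hodge structure on the complement of $\{z_1\cdots z_k=0\}$ in a polydisc. After shrinking the polydisc, the following hold for every $\epsilon>0$.
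\begin{enumerate}
\item[(N1)] A flat section over a product of sectors has norm $O(|z_1\cdots z_k|^{-\epsilon})$.
\item[(N2)] If the last nonzero Hodge bundle is a line bundle, trivialized by a section $\omega$ of moderate growth, then there are rational numbers $a_i$ such that
$$C^{-1}\prod_i|z_i|^{a_i}\leq\|\omega\|\leq C_\epsilon\prod_i|z_i|^{a_i-\epsilon}.$$
\end{enumerate}
For (N2), extract roots of the $z_i$ to make the monodromy unipotent. Then $\omega$ is a monomial times a generator $\sigma$ of the extended Hodge bundle, and $\|\sigma\|^{\pm1}$ grows at most like a power of $|\log|z_1\cdots z_k||$. The lower bound needs no $\epsilon$, because $-\log\|\sigma\|$ is plurisubharmonic and hence, with this growth, bounded above.

\begin{proposition}\label{real}
The distribution $h_\RR$ is a locally integrable function. For every $\epsilon>0$ and $f\in S_\RR\setminus\Delta$,
$$|h_\RR(f)|\leq C_\epsilon\left(\frac{|f|^D}{|\Delta(f)|}\right)^{\epsilon}e^{-u(f)/2}.$$
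\end{proposition}

\begin{proof}
Take a dyadic partition of unity $1=\sum_{j\geq0}\chi_j$ on $\RR^n$, with $\chi_j$ supported on $|x|\asymp2^j$ for $j\geq1$. Then $h_\RR=\sum_jI_{\chi_j}$ as distributions. Let $\gamma\geq0$ be a Schwartz function, positive near a given point, with $\widehat\gamma$ of compact support. We have
$$\int\gamma(f)|I_{\chi_j}(f)|^2\,df=\iint\chi_j(x)\chi_j(y)\,\widehat\gamma(v(x)-v(y))\,dx\,dy.$$
On the support of the integrand, $y$ is within $O(2^{-j(d-1)})$ of $\pm x$. The right side is therefore $O(2^{-jn(d-2)})$, and the series converges in $L^2_{\rm loc}$.

We next identify $h_\RR$ off $\Delta$. Inserting the factor $e^{-t|x|^d}$ and using polar coordinates, we find
$$h_\RR(f)=c\lim_{t\to0^+}\int_{|x|=1}\frac{\Omega}{\bigl(f(x)+it(\sum_jx_j^2)^{d/2}\bigr)^m}$$
as distributions, for a constant $c$. The integrand is a closed holomorphic form near the real unit sphere in $\CC^n$. If $f\notin\Delta$, then $\nabla f$ does not vanish on the sphere. Move the sphere by $x\mapsto x+is\nabla f(x)$, for small $s\geq0$. The expression in parentheses then has imaginary part at least $(s|\nabla f(x)|^2+t)/2$, so the integral is unchanged.

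Now fix $s>0$ and let $t$ tend to zero. The convergence is locally uniform in $f$, and we obtain $h_\RR(f)=c\int_{\Gamma_f}\omega_f$, where $\Gamma_f$ is the image of the deformed sphere in $\PP^{n-1}\setminus V_f$. The class of $\Gamma_f$ is locally constant in $f$ and invariant under positive dilations. In particular,
$$|h_\RR(f)|\leq C\|\Gamma_f\|\,e^{-u(f)/2}.$$

Take a log resolution of $(\PP(S),\Delta)$ over $\RR$. Its real points are covered by finitely many real charts in which the boundary is $\{z_1\cdots z_k=0\}$. On each orthant of such a chart, $\Gamma_f$ and $\Gamma_{-f}$ give flat sections of the dual local system. Since $|\Delta(f)|/|f|^D=O(|z_1\cdots z_k|)$, the estimate follows from (N1).
\end{proof}

It remains to justify the estimate in one variable.

\begin{proof}[Proof of Lemma~\ref{onevar}]
We may assume that $w$ is not constant. The Riesz representation gives
$$w(\tau)=c+\int\log\frac{|\tau-\zeta|}{1+|\zeta|}\,d\nu(\zeta),$$
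where $\nu$ is a positive measure of mass $\beta\in(0,b]$. For $|\tau|\leq1$ the fraction is at most one, so $w(\tau)\leq c$. For the same $\tau$, Jensen's inequality gives
$$e^{c-w(\tau)}\leq\int\left(\frac{1+|\zeta|}{|\tau-\zeta|}\right)^{b}\frac{d\nu(\zeta)}{\beta}.$$
As $b<\kappa$, the integral of the integrand over $\{\tau\in K:|\tau|\leq1\}$ is bounded independently of $\zeta$.
\end{proof}

\begin{remark}\label{quadrics}
If $d=2$, put $u(f)=\log|\det f|$. The formula for Gaussian integrals and dominated convergence show that $h_\CC=c\,e^{-u}$, and that $h_\RR$ is a function with $|h_\RR|=c'e^{-u/2}$. Formula (\ref{equiv}) and the proof of Lemma~\ref{average} are unchanged. The estimate (N2), with $e^{-u/2}$ in place of $\|\omega\|$, is immediate. We will therefore use the results of this section for all $d\geq2$.
\end{remark}

\section{Rational singularities and absolute convergence}

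We first recall the form of Inversion of Adjunction that we need. Let $X$ be a subscheme of a smooth variety $V$. For a divisor $E$ over $V$, let $k_E$ be its coefficient in the relative canonical divisor, and let $b_E$ be the order along $E$ of the ideal of $X$. For a closed subset $W$, the minimal log discrepancy $\mld(W;V,r\cdot X)$ is the infimum of $k_E+1-rb_E$ over the $E$ with center in $W$. Similarly, $\mld(W;X)$ is the infimum of the log discrepancies of the divisors over $X$ with center in $W$.

\begin{theorem}\label{ioa}{\rm (\cite[Corollary 3.2]{EM})}
If $X\subset V$ is a normal local complete intersection subvariety of codimension $r$, and $W\subset X$ is a proper closed subset, then
$$\mld(W;X)=\mld(W;V,r\cdot X).$$
\end{theorem}

This leads to a description of (i) by volumes. It is known in greater generality (see \cite{AA}, \cite{Re}, \cite{GHS}), but the proof is short.

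\begin{lemma}\label{tubes}
Condition {\rm (i)} of Theorem~\ref{main} holds if and only if
$$\vol\{x\in\CC^n:\ |x|\leq1,\ |F(x)|\leq t\}=O(t^{2r})\qquad(t>0).$$
In that case $n>dr$.
\end{lemma}

\begin{proof}
Assume (i). Then $X$ is a normal cone, hence irreducible. It is Gorenstein with rational singularities, hence canonical. By Theorem~\ref{ioa}, we have $k_E+1-rb_E\geq1$ whenever the center of $E$ lies in $X_{\rm sing}$. For the blow-up of the origin, this says $n-dr\geq1$.

Choose a log resolution of $(\CC^n,X)$ which is the blow-up of $X$ over $\CC^n\setminus X_{\rm sing}$. The divisor $E_0$ dominating $X$ has $b_0=1$ and $k_0=r-1$. All other components of the boundary have $k_i\geq rb_i$. In each of finitely many charts, we must integrate $\prod_i|z_i|^{2k_i}$ over the set $\prod_i|z_i|^{b_i}\leq Ct$. The result is at most a constant times
$$t^{2r}\int\prod_{i\neq0}|z_i|^{2(k_i-rb_i)}=O(t^{2r}).$$
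Indeed, if $E_0$ meets the chart, we integrate over $z_0$ first. Otherwise, we bound the indicator function by $(Ct)^{2r}\prod_i|z_i|^{-2rb_i}$.

Conversely, the volume estimate makes $|F|^{-2c}$ locally integrable for every $c<r$, on all of $\CC^n$ by homogeneity. Hence every component of $X$ has codimension $r$. At a general point of a generically nonreduced component, the ideal of $X$ would lie in $(z_1,\ldots,z_{r-1},z_r^2)$ for suitable coordinates. That ideal has log canonical threshold $r-\frac12$, so this is impossible. Thus $X$ is a reduced complete intersection.

By Fatou's lemma, the generator $dx/dF$ of $\omega_X$ is square integrable on the smooth locus of $X$ near the origin, and hence on bounded sets. It therefore extends holomorphically to a resolution $\pi:X'\to X$, that is, $\pi_*\omega_{X'}=\omega_X$. For a reduced Gorenstein scheme this forces the conductor to be trivial, so $X$ is normal. Kempf's criterion now gives rational singularities.
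\end{proof}

From now on we assume that $2d$ divides $n$. This is harmless: adding variables replaces $X$ by its product with an affine space, and we replace $\varphi$ by its product with a fixed Schwartz function of integral one.

To pass from the weights in (\ref{conv}) to arbitrary ones, we use the averages
$$A_\rho(f)=\int_{B_K}|h_K(f+\rho\eta)|\,d\eta\qquad(f\in S_K,\ \rho>0).$$

\begin{lemma}\label{weights}
There is a continuous seminorm $N$ on the Schwartz space of $K^n$ such that
$$|I_\varphi(f)|\leq N(\varphi)\sum_{k\geq0}2^{-k/d}A_{2^k}(f)\qquad(f\in S_K).$$
\end{lemma}

\begin{proof}
We may average $\varphi$ over the group $\mu_d(K)$ of $d$th roots of unity in $K$. Note that $v$ embeds $(K^n\setminus\{0\})/\mu_d(K)$ as a closed submanifold of $S_K^\vee\setminus\{0\}$.

Choose $\chi\in C_c^\infty(S_K^\vee)$ equal to one near the origin, and $\beta\in C_c^\infty(S_K^\vee\setminus\{0\})$ with $\sum_{j\in\ZZ}\beta(2^{dj}\xi)=1$ for $\xi\neq0$. Write
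$$\varphi=\varphi(0)\,\chi\circ v+\sum_{j\in\ZZ}\varphi_j,\qquad
\varphi_j(x)=\bigl(\varphi(x)-\varphi(0)\chi(v(x))\bigr)\beta(2^{dj}v(x)).$$
The functions $\varphi_j(2^{-j}x)$ are supported in a fixed annulus. Any fixed $C^l$ norm of them is $O(2^{-j})$ for $j\geq0$, since the first factor vanishes at the origin. For $j<0$ it is $O(2^{-L|j|})$, for any chosen $L$. The implied constants are continuous seminorms of $\varphi$.

Extending from the submanifold by a fixed tubular neighborhood, we get Schwartz functions $\gamma_j$ with
$$\varphi_j(x)=\widehat\gamma_j(2^{dj}v(x)),\qquad|\gamma_j(\eta)|\leq c_j(1+|\eta|)^{-\kappa M-1},$$
where the $c_j$ satisfy the same bounds. By (\ref{conv}),
$$I_{\varphi_j}(f)=\int\gamma_j(\eta)\,h_K(f+2^{dj}\eta)\,d\eta.$$
Formula (\ref{conv}) also applies to $\chi\circ v$. Changing variables and summing over $j$, with $L$ large, gives
$$|I_\varphi(f)|\leq N(\varphi)\int_{S_K}(1+|\eta|)^{-\kappa M-1/d}\,|h_K(f+\eta)|\,d\eta.$$
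We finish by splitting this integral into dyadic shells.
\end{proof}

We are now ready for the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (ii), and let $\varphi$ be a Gaussian. The measure $F_*(\varphi\,dx)$ has integrable Fourier transform, hence bounded density. This gives the estimate in Lemma~\ref{tubes}, and so (i).

Now assume (i). It is enough to prove that
\begin{equation}\label{goal}
\int_{K^r}A_1(f_\theta)\,d\theta<\infty.
\end{equation}
Indeed, homogeneity gives
\begin{equation}\label{scaling}
\int_{K^r}A_\rho(f_\theta)\,d\theta=\rho^{\kappa(r-n/d)}\int_{K^r}A_1(f_\theta)\,d\theta,
\end{equation}
and $r<n/d$ by Lemma~\ref{tubes}. Lemma~\ref{weights} then bounds $|I_\varphi(f_\theta)|$ by $N(\varphi)$ times a fixed integrable function of $\theta$, which implies (A).

Let first $K=\CC$. Choose a Schwartz function $\gamma\geq0$, positive near the origin, such that $\widehat\gamma$ has compact support. Then $\varphi=\widehat\gamma\circ v$ has compact support too. For $t>0$ we have
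$$\int_{\CC^r}I_\varphi(f_\theta)\,e^{-t^2|\theta|^2}\,d\theta=\frac{\pi^r}{t^{2r}}\int_{\CC^n}\varphi(x)\,e^{-|F(x)|^2/4t^2}\,dx.$$
By Lemma~\ref{tubes}, the right side is bounded independently of $t$. On the other hand, (\ref{conv}) and Theorem~\ref{positivity} give
$$I_\varphi(f_\theta)=c\int_S\gamma(\eta)\,e^{-u(f_\theta+\eta)}\,d\eta\geq c'A_\rho(f_\theta)\geq0$$
for some small $\rho>0$ and some $c'>0$. Monotone convergence as $t\to0$, together with (\ref{scaling}), proves (\ref{goal}).

Let now $K=\RR$. Consider the map $\Phi(\theta,\eta)=f_\theta+\eta$ on $\CC^r\times S$. Take a proper birational morphism $\pi:Y\to\PP^r\times S$ over $\RR$, with $Y$ smooth, which is an isomorphism over $\Phi^{-1}(S\setminus\Delta)$, and such that the complement of this open set in $Y$ is a simple normal crossing divisor over $\RR$. The real points of $Y$ lying over $\PP^r(\RR)\times B_\RR$ form a compact set. It is therefore enough to prove convergence near one such point.

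Choose real coordinates at that point in which the divisor is $\{z_1\cdots z_k=0\}$. The Jacobian of $\pi$ with respect to $d\theta\,d\eta$ is a unit times $\prod_iz_i^{e_i}$, with $e_i\in\ZZ$. Let $a_i$ be the exponents given by (N2) for the pullback of $\omega$. By the complex case and (\ref{scaling}), the function $e^{-u\circ\Phi}$ is integrable on $\CC^r\times2B_\CC$. The lower bound in (N2) then gives
$$a_i+e_i>-1\qquad\text{for all }i.$$
The pullback of $|f|^D/|\Delta(f)|$ is bounded by a negative power of $|z_1\cdots z_k|$. By Proposition~\ref{real} and the upper bound in (N2), the integrand in (\ref{goal}), including the Jacobian, is $O(\prod_i|z_i|^{a_i+e_i-\epsilon})$ for every $\epsilon>0$. For small $\epsilon$, this is integrable over the real points of the chart.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{fano}]
Condition (i) implies $n>dr$ by Lemma~\ref{tubes}. Conversely, let $n>dr$. Then $X$ is a complete intersection of dimension at least two with an isolated singularity, so it is normal. Blowing up the vertex resolves it, with discrepancy $n-dr-1\geq0$. Thus $X$ is canonical, (i) holds, and Theorem~\ref{main} applies.
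\end{proof}

The pointwise estimates come from combining Lemma~\ref{weights} with Lemma~\ref{average}.

\begin{proof}[Proof of Theorem~\ref{pointwise}]
Let $\rho\geq1$. For $K=\CC$, Lemma~\ref{average} with $p=1$ gives $A_\rho(f)\leq Ce^{-U(f)}$.

For $K=\RR$, choose real coordinates on $S$ in which $\Delta$ is, up to a scalar, monic in the first variable. Integrating in that variable first shows that
$$\int_{B_\RR}|\Delta(f+\rho\eta)|^{-3\epsilon}\,d\eta\leq C_\epsilon\,\rho^{-3\epsilon D}\qquad\text{if }3\epsilon D<1.$$
We apply H\"older's inequality, with exponents $3$ and $3/2$, to the bound in Proposition~\ref{real}. Lemma~\ref{average} with $p=3/2$ then gives
$$A_\rho(f)\leq C_\epsilon(1+|f|)^{\epsilon D}e^{-U(f)/2}.$$
By Lemma~\ref{weights}, both estimates of the theorem hold with $e^{-U}$ in place of $J$.

It remains to show that $J$ and $e^{-U}$ are comparable. Write $x$ for the original variables and $x'$ for those that were added, and put $\varphi_0=e^{-|x|^{2d}-|x'|^{2d}}$. If $f$ depends only on $x$, then $I_{\varphi_0}(f)$ is a fixed positive multiple of $J(f)$. The upper bound follows from what we just proved.

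For the lower bound, write $\varphi_0=e^{-Q\circ v}$, where $Q$ is a positive semidefinite Hermitian form on $S^\vee$. For $0<t\leq1$, the function $e^{-Q(\xi)-t|\xi|^2}$ is the Fourier transform of a centered Gaussian probability density $\gamma_t$. Here $|\xi|$ is any Hermitian norm. The covariances are bounded, so $\int_{B_\CC}\gamma_t$ is bounded below independently of $t$. Since $u\leq U(f)$ on $f+B_\CC$, we get
$$I_{\varphi_0}(f)=c\lim_{t\to0}\int\gamma_t(\eta)\,e^{-u(f+\eta)}\,d\eta\geq c'e^{-U(f)},$$
with $c'>0$. The restriction of $U$ to the forms in $x$ is the required plurisubharmonic function.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{degenerate}]
We may assume $\dim Z\geq1$. Let $\lambda\geq1$, and let $\theta\in Z$ satisfy $\lambda\leq|\theta|\leq2\lambda$. Let $g$ be the identity on the subspace attached to $\theta$, and multiplication by $\lambda^{-1/q}$ on its orthogonal complement. The forms $(f_{\theta'}+\eta)\circ g$, for $|\theta'-\theta|\leq1$ and $\eta\in B_\CC$, lie in a bounded set independent of $\lambda$ and $\theta$. By (\ref{equiv}), we obtain $A_1(f_{\theta'})\geq c\lambda^{-2s/q}$.

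The set of these $\theta'$ has volume at least $c'\lambda^{2\dim Z}$. Its contribution to the convergent integral (\ref{goal}) must tend to zero as $\lambda\to\infty$. Hence $\dim Z<s/q$.
\end{proof}

\begin{remark}\label{example}
The equality of the degrees is needed in Theorem~\ref{main}. Take $F_1=x_1$ and $F_2=x_1^2+\cdots+x_4^2$ on $\CC^4$. They define an ordinary double point of dimension two, which is rational. For $\varphi=e^{-|x|^2}$, a Gaussian computation gives
$$|I_\varphi(f_\theta)|=\frac{\pi^4}{(1+|\theta_2|^2)^2}\exp\left(-\frac{|\theta_1|^2}{4(1+|\theta_2|^2)}\right).$$
The integral over $\theta_1$ is a positive multiple of $(1+|\theta_2|^2)^{-1}$, which is not integrable on $\CC$.
\end{remark}

\end{document}
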